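\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newcommand{\IP}{\mathbb P}
\newcommand{\DP}{\mathrm P}
\newcommand{\R}{\mathbb R}
\newcommand{\bN}{\mathbf N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sF}{\mathsf F}
\newcommand{\sU}{\mathsf U}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cvlaw}{\stackrel{(d)}{\longrightarrow}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{\textbf{KPZ Fluctuations Throughout the Intermediate Disorder Regime
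for Brownian Directed Polymers in Poisson Environment}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Brownian directed polymer among Poisson points in dimension $1+1$.
Cosco showed that its partition function converges to the solution of the
stochastic heat equation when the disorder is tuned so that the length of the
polymer matches the crossover time. We remove this tuning. If the disorder
vanishes, however slowly, and the polymer is much longer than the crossover
time, then the free energy has Tracy--Widom GOE fluctuations and the
point-to-point free energies converge to the directed landscape. For all fixed
parameters we prove the exponents $1/3$ and $2/3$, with bounds that match up to
constants. The main tool is an integration by parts formula for translations of
the Poisson points.
\end{abstract}

\tableofcontents

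\section{Introduction}

A directed polymer is a random path reweighted by the impurities it visits. In
one space dimension, its fluctuations should be those of the
Kardar--Parisi--Zhang (KPZ) class. Most proofs of this prediction concern
exactly solvable models. We consider here a Brownian path in a Poisson cloud,
for which no exact solution is known. The survey \cite{CC} gives an account of
this model.

\subsection{The model and its context}

Let $(B,\DP_x)$ be a real Brownian motion started at $x$, let $\rho(t,x)$ be
the heat kernel, and let $\DP_{s,x}^{t,y}$ be the Brownian bridge. Under $\IP$,
let $\omega$ be a Poisson process on $\R\times\R$ with intensity
$\nu\,\dd s\,\dd x$. We write $\IP[X]$ for an expectation, and likewise for
other measures. Given $r>0$ and $\beta\ne0$, put
$V_{s,t}(B)=\{(u,z):s<u\le t,\ |z-B_u|\le r/2\}$. The \emph{point-to-line} and
\emph{point-to-point partition functions} are
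\[
Z_t(x)=\DP_x\big[e^{\beta\omega(V_{0,t})}\big],\qquad
Z(x,s;y,t)=\rho(t-s,y-x)\,\DP_{s,x}^{t,y}\big[e^{\beta\omega(V_{s,t})}\big].
\]
The \emph{polymer measure} $\mu_x$ has density
$e^{\beta\omega(V_{0,t})}/Z_t(x)$ with respect to $\DP_x$. We set
\[
Z_t=Z_t(0),\qquad \lambda=e^\beta-1,\qquad W_t=e^{-\lambda\nu rt}Z_t,\qquad
p=p(\beta,\nu,r)=\lim_{t\to\infty}t^{-1}\IP[\ln Z_t].
\]

The model is due to Comets and Yoshida \cite{CY}. They bounded the wandering
exponent above by $3/4$ and placed the fluctuation exponent between $1/8$ and
$1/2$. The predicted values are $2/3$ and $1/3$, and Conjecture 1.1 of
\cite{Cosco} asserts that $(\ln Z_t-pt)/t^{1/3}$ converges to a multiple of the
Tracy--Widom GOE law.

\subsection{KPZ universality and intermediate disorder}

The coupling constant of the model, and the time measured in units of the
crossover time $\kappa^{-2}$, are
\[
\kappa=\nu r^2\lambda^2,\qquad T=\kappa^2t.
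\]
Following the work of Alberts, Khanin and Quastel \cite{AKQ} on lattice
polymers, Cosco \cite[Theorems 2.1 and 2.2]{Cosco} proved that
\begin{equation}\label{eq:cosco}
W_t\cvlaw\mathcal Z_{\beta^*}\qquad\text{if}\quad
T\to(\beta^*)^4\in(0,\infty),\quad\kappa r\lambda\to0,\quad\kappa r\to0,
\end{equation}
together with the point-to-point analogue. Here $\mathcal Z_{\beta^*}$ is the
total mass at time $1$ of the solution of
$\partial_t\mathcal Z=\frac12\partial_x^2\mathcal Z+\beta^*\mathcal Z\xi$
started from $\delta_0$, where $\xi$ is a space-time white noise.

As $\beta^*\to\infty$, the continuum model has Tracy--Widom fluctuations
\cite{ACQ} and converges to the directed landscape \cite{Wu}. Combined with
\eqref{eq:cosco}, this describes the polymer only when $T$ diverges at some
unspecified slow rate. On the lattice, Tracy--Widom fluctuations are predicted
for $\beta=n^{-\alpha}$ and all $\alpha<1/4$. They were proved for
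perturbations of the log-gamma polymer by Krishnan and Quastel \cite{KQ}, and
for general weights and $1/5<\alpha<1/4$ by Ransford \cite{Ran}. For the
solvable O'Connell--Yor polymer, the exponents in this regime were found in
\cite{MSV}.

The \textbf{main results} of this paper cover every rate of divergence of $T$
(Theorems \ref{th:goe} and \ref{th:dl}). They also give the exact order of the
fluctuations when the disorder does not vanish (Theorem \ref{th:exp}).

The results are stated in Section \ref{sec:results}. In Section \ref{sec:ibp}
we express covariances of free energies through the time that two polymers
spend close together before they meet. Gaussian integration by parts was
combined with Stein's method by Gu and Quastel \cite{GQ} to recover the
invariant measure of the KPZ equation, and an identity between covariances and
coalescence for the O'Connell--Yor polymer appears in \cite{RSZZ}. In those
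models the cancellations are exact, whereas here they have to be estimated.
Section \ref{sec:id} provides the tools to identify the limit. It starts from
the formula of Matetski, Quastel and Remenik \cite{MQR}, and uses the fact that
a local change of the profile is almost a rank one perturbation of their
kernel. An exact version of this mechanism appears for TASEP in \cite{NQR}. The
theorems are proved in Section \ref{sec:proofs}.

\section{Main results}\label{sec:results}

We consider a sequence of parameters $(\beta,\nu,r,t)$, whose index is omitted,
and three conditions:
\[
\text{(a) }T\to\infty,\qquad\text{(b) }\sup|\beta|<\infty,\qquad
\text{(c) }\kappa r=\nu r^3\lambda^2\to0.
\]

\begin{remark}
No relation is imposed between the rates in (a) and (c). For fixed $\nu$ and
$r$ the conditions read $t^{-1/4}\ll|\beta|\ll1$. For fixed $\beta$ and $r$
they read $t^{-1/2}\ll\nu\ll1$.
\end{remark}

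\begin{theorem}\label{th:goe}
If (a), (b) and (c) hold, then
\[
\frac{\ln Z_t-pt}{\frac12T^{1/3}}\cvlaw F_{\mathrm{GOE}}.
\]
\end{theorem}

Let $\cL$ be the directed landscape \cite{DOV}. Define the scales
$H=(T/2)^{1/3}$ and $\ell=2H^2/\kappa=\sqrt{2tH}$, and put
\[
\cY(x,s;y,u)=H^{-1}\Big(\ln\big(\ell\,Z(\ell x,ts;\ell y,tu)\big)-pt(u-s)\Big).
\]

\begin{theorem}\label{th:dl}
If (a), (b) and (c) hold, then the finite-dimensional distributions of $\cY$
converge to those of $\cL$. In particular $\cY(0,0;0,1)\cvlaw F_{\mathrm{GUE}}$.
\end{theorem}

The next result does not need (c), so it applies to all fixed parameters.

\begin{theorem}\label{th:exp}
For every $A>0$ there are $c,C\in(0,\infty)$ such that, whenever
$0<|\beta|\le A$, $\kappa r\le A$ and $T\ge C$,
\begin{gather*}
cT^{2/3}\le\Var(\ln Z_t)\le CT^{2/3},\qquad 0\le pt-\IP[\ln Z_t]\le CT^{1/3},\\
c\kappa^{1/3}t^{2/3}\le\IP\mu_0\big[|B_t|\big]
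\le\IP\mu_0\Big[\sup_{s\le t}|B_s|\Big]\le C\kappa^{1/3}t^{2/3}.
\end{gather*}
\end{theorem}

Finally, after the right centering, \eqref{eq:cosco} holds uniformly over all
times beyond the crossover.

\begin{corollary}\label{cor}
If (b) and (c) hold, then $p-\lambda\nu r\sim-\kappa^2/24$, and for every
bounded Lipschitz function $\phi$,
\[
\sup_{t\ge\kappa^{-2}}\bigg|\IP\Big[\phi\Big(\frac{\ln Z_t-pt}{T^{1/3}}\Big)\Big]
-\IP\Big[\phi\Big(\frac{\ln\mathcal Z_{T^{1/4}}+T/24}{T^{1/3}}\Big)\Big]\bigg|
\longrightarrow0.
\]
\end{corollary}

The lattice counterpart of the first assertion is due to Nakashima \cite{Nak}.

\begin{remark}[What is not proved]
We do not prove Conjecture 1.1 of \cite{Cosco} at fixed parameters. There,
$2(\ln Z_t-pt)/T^{1/3}$ is tight by Theorem \ref{th:exp}, and its limit points
are close to $F_{\mathrm{GOE}}$ when $\kappa r$ is small by Theorem
\ref{th:goe}. Condition (c) enters the proofs of the theorems only through
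Proposition \ref{prop:gamma}(iii). Also, unlike \eqref{eq:cosco}, our results
assume that $\beta$ stays bounded.
\end{remark}

\section{Integration by parts along translations}\label{sec:ibp}

\subsection{Some useful facts}

Brownian scaling replaces $(\nu,r,t)$ by $(\nu r^3,1,t/r^2)$ and preserves $T$.
From now on we therefore assume $r=1$, $|\beta|\le A$ and $\kappa\le A$. The
constants $c,C$ depend only on $A$ unless we say otherwise. Note that
$c|\beta|\le|\lambda|\le C|\beta|$. We write $F(x)=\ln Z_t(x)$, which has all
exponential moments by Jensen's inequality. Under $\mu_x$ the path moves freely
after time $t$.

\begin{itemize}
\item \emph{Symmetries.} The law of $\omega$ is invariant under translations,
reflections and the shears $(s,z)\mapsto(s,z+a(s))$. In particular the field
$Z(x,0;y,t)/\rho(t,y-x)$ is stationary in $x$ and in $y$ separately, and its
law is invariant under $(x,y)\mapsto(y,x)$ and $(x,y)\mapsto(-x,-y)$.
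\item \emph{Switching.} Exchanging pieces of two paths at their meeting points
does not change their total energy. By the usual reflection argument, for
$x<x'$ the ratio $Z(x',0;y,t)/Z(x,0;y,t)$ is non-decreasing in $y$. Switching
between the first and last meeting times shows that the probability that a
point-to-point polymer visits $[m,\infty)$ is non-decreasing in both endpoints.
\end{itemize}

\subsection{The formula}

Let $P_x(s,z)=\mu_x(|B_s-z|\le1/2)$, $P_x'=\partial_zP_x$ and
$f(u)=\ln(1+\lambda u)$. Adding the point $(s,z)$ to $\omega$, where
$0<s\le t$, changes $F(x)$ by $f(P_x(s,z))$. For $x<y$ define a random measure
on $[0,1]\times(0,t]\times\R$ by
\[
\mathfrak m_{x,y}=\mathfrak m_{y,x}
=\nu\,u f'(uP_x)f'(uP_y)\,(P_xP_y'-P_x'P_y)\,\dd u\,\dd s\,\dd z,
\]
and let $\Gamma_{x,y}$ be its mass. The ratio of the densities of $B_s$ under
$\mu_y$ and $\mu_x$ is non-decreasing. Hence so is $P_y/P_x$, and
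$\mathfrak m_{x,y}$ is a positive measure.

\begin{proposition}\label{prop:ibp}
Let $X=\sum_ic_iF(x_i)$ be a finite sum, and let $\phi\in C^1$ be such that
$\phi$ and $\phi'$ grow at most exponentially. For $y_1<y_2$,
\[
\IP\big[\phi(X)(F(y_2)-F(y_1))\big]=\sum_ic_i\int_{y_1}^{y_2}\sgn(x_i-y)\,
\IP\Big[\int\phi'(X+\zeta)\,\dd\mathfrak m_{x_i,y}\Big]\dd y,
\]
where $\zeta=\sum_ic_if(uP_{x_i})$ satisfies $|\zeta|\le|\beta|\sum_i|c_i|$.
\end{proposition}

\begin{proof}
First keep only the points $(s_j,z_j)$ of $\omega$ in $(0,t]\times[-M,M]$. Then
$F(y)$ is a smooth function of $(y,z_1,z_2,\dots)$ and is invariant under a
common translation, so $\partial_yF=-\sum_j\partial_{z_j}F$. By the Mecke
equation \cite[Theorem 4.1]{LP}, the left-hand side equals
\[
-\nu\int_{y_1}^{y_2}\dd y\int_0^t\dd s\int_{-M}^M\dd z\
\IP\Big[\phi\Big(X+\sum_ic_if(P_{x_i})\Big)\,\partial_zf(P_y)\Big].
\]
Let $M\to\infty$. The polymer measures converge in total variation, $P_y'$ is a
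difference of two translates of the density of $B_s$, and the exponential
moments of $F$ are bounded in $M$. So the identity holds with $M=\infty$.

Now put $\Psi(u,z)=\phi(X+\zeta)$ and $G(u,z)=f(uP_y)$. Then $G(0,\cdot)=0$,
and an integration by parts gives
\begin{align*}
\partial_u\int\Psi\,\partial_zG\,\dd z
&=\int(\partial_u\Psi\,\partial_zG-\partial_z\Psi\,\partial_uG)\,\dd z\\
&=\sum_ic_i\int\phi'(X+\zeta)\,uf'(uP_{x_i})f'(uP_y)
(P_{x_i}P_y'-P_{x_i}'P_y)\,\dd z.
\end{align*}
Integrating over $u\in[0,1]$ finishes the proof.
\end{proof}

For the rest of the section, fix $x<y$ and let $(B^1,B^2)$ have law
$\mu=\mu_x\otimes\mu_y$. Let $D=B^2-B^1$, let $\sigma$ be the first zero of
$D$, and let $E_s=\{D_s<1,\ \sigma>s\}$. We have
$\int P_xP_y'\,\dd z=\mu(0<D_s<1)-\mu(-1<D_s<0)$, which equals $\mu(E_s)$ by
switching at $\sigma$. Therefore, with $J=2\int_0^t\mu(E_s)\,\dd s$ and
$\pi_x(s)=\sup_zP_x(s,z)$,
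\begin{equation}\label{eq:GJ}
c\kappa J\le\Gamma_{x,y}\le C\kappa J,\qquad
\Big|\Gamma_{x,y}-\frac\kappa2J\Big|
\le C\kappa\int_0^t(\pi_x(s)+\pi_y(s))\,\mu(E_s)\,\dd s.
\end{equation}

\subsection{Erasing a time slab}

A positive functional $\Phi(\omega)$ with finite moments is \emph{admissible}
if adding one point changes $\ln\Phi$ by at most $2|\beta|$. For $n\le4$, let
$\varpi$ be the density of $\bigotimes_{i\le n}\mu_{x_i}$ with respect to
$\bigotimes_{i\le n}\DP_{x_i}$. Let $\varpi^I$ be the same density after
erasing the points whose time lies in an interval $I$.

\begin{lemma}\label{lem:erase}
For admissible $\Phi$ and any $n$ fixed paths,
$\IP[\Phi\varpi]=e^{O(\kappa|I|)}\IP[\Phi\varpi^I]$.
\end{lemma}

\begin{proof}
We may assume $I\subset(0,t]$. Condition on the environment outside $I$. Put
$\Psi=\Phi/\prod_iZ_t(x_i)$, and on $I\times\R$ put
$g(s,z)=\prod_i(1+\lambda\mathbf 1_{|z-B^i_s|\le1/2})$. The Boltzmann weight of
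the slab changes the intensity from $\nu$ to $\nu g$ and produces the factor
\[
\exp\Big(\nu\int(g-1)\Big)=\exp\big(n\lambda\nu|I|+O(\kappa|I|)\big).
\]
Let $\IP_u$ be the Poisson law with intensity $\nu(1+u(g-1))$ in the slab. By
the perturbation formula \cite[Chapter 19]{LP},
\[
\big|\partial_u\IP_u[\Psi]\big|
\le\nu\int|g-1|\;\IP_u\big[|\Psi(\omega+\delta_{s,z})-\Psi(\omega)|\big]\dd s\,\dd z
\le C\kappa|I|\,\IP_u[\Psi].
\]
So the conditional mean of $\Phi\varpi$ is $e^{O(\kappa|I|)}k\,\varpi^I$, where
$k$ does not depend on the paths. Integrating over the paths shows that $k$ is
$e^{O(\kappa|I|)}$ times the conditional mean of $\Phi$.
\end{proof}

\subsection{The time spent close together before meeting}

Let $m(s)$ be the density of $\sigma$ under $\mu$. We take the version obtained
by integrating $\varpi$ against the Brownian pair conditioned on $\sigma=s$, so
that Lemma \ref{lem:erase} applies to it. The next lemma is deterministic, and
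the environment outside the slab is arbitrary.

\begin{lemma}\label{lem:slab}
Let $R\ge1$, $a=(s-R)_+$ and $I=[a,a+2R]$. Suppose that $\omega$ has no point
with time in $I\cap(0,t]$. If $s\ge R$, then
\begin{equation}\label{eq:slab1}
e^{-1/(2R)}m(s)\le2\mu(E_s)\le(1+CR^{-1/2})\,m(s)+CR^{-2}\mu(\sigma\in I).
\end{equation}
If $s<R$ and $y-x\ge8R^{3/4}$, then
\begin{equation}\label{eq:slab2}
\mu(E_s)+m(s)\le C(y-x)^{-3}\mu(\sigma\in I).
\end{equation}
\end{lemma}

\begin{proof}
Condition on the paths up to time $a$. We may assume that $\sigma>a$, that
$D_a=d>0$ and, after a translation, that $B^1_a+B^2_a=0$. On $I$ the paths are
Brownian motions weighted by $G(z_1)G(z_2)$, where $z_1,z_2$ are their final
positions. The function $G$ is the same for both paths. Put $w=z_2-z_1$ and
$g(z)=G(z)e^{-z^2/(4R)}$.

Consider an event for $D$ on which the unweighted final value of $D$ has
sub-probability density $k(w)$. The sum and the difference of two Brownian
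motions are independent, and $(z_1+z_2)^2=2z_1^2+2z_2^2-w^2$. So, up to a
common factor, the event has probability
\[
\mathcal Q(k)=\iint g(z_1)g(z_2)\,e^{w^2/(8R)}k(w)\,\dd z_1\dd z_2.
\]
With $u=s-a\le R$, the kernels for $\mu(\sigma\in I)$, $m(s)$ and $\mu(E_s)$ are
\begin{gather*}
k_I=\rho(4R,d+|w|),\qquad k_m=\frac du\,\rho(2u,d)\,\rho(4R-2u,w),\\
k_E=\int_0^1\big(\rho(2u,d-v)-\rho(2u,d+v)\big)\rho(4R-2u,w-v)\,\dd v.
\end{gather*}
Let $g_j$ be the integral of $g$ over $[j\sqrt R,(j+1)\sqrt R]$, and let
$\Sigma=\sum_jg_j^2$. Keeping only the diagonal squares gives
\begin{equation}\label{eq:diag}
\mathcal Q(k_I)\ge cR^{-1/2}e^{-d^2/(7R)}\Sigma.
\end{equation}
In the other direction $\sum_jg_jg_{j+i}\le\Sigma$ for all $i$. Hence, for any
Gaussian density $\mathsf n$ of variance at least $R$,
\begin{equation}\label{eq:schur}
\iint g(z_1)g(z_2)\,\mathsf n(w)\,\dd z_1\dd z_2\le CR^{-1/2}\Sigma.
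\end{equation}

\emph{Large $d$.} The function $e^{w^2/(8R)}\rho(4R-2u,w-v)$ is such a density
multiplied by $\sqrt{2R/u}\,e^{v^2/(4u)}$. If $d\ge8R^{3/4}$, then
\[
\mathcal Q(k_E)+\mathcal Q(k_m)
\le C\Sigma\big(u^{-1}e^{-3d^2/(16u)}+d\,u^{-2}e^{-d^2/(4u)}\big)
\le C\Sigma e^{-d^2/(6R)}\le Cd^{-3}\mathcal Q(k_I).
\]
This proves \eqref{eq:slab2}, and the upper bound in \eqref{eq:slab1} for these
$d$.

\emph{The case $u=R$.} The form $\mathcal Q$ only sees the even part of a
kernel, and the even part of $k_E$ is
\[
k_m(w)\int_0^1\frac{2R}d\sinh\Big(\frac{dv}{2R}\Big)\cosh\Big(\frac{wv}{2R}\Big)
e^{-v^2/(2R)}\,\dd v.
\]
The integral is at least $\frac12e^{-1/(2R)}$, which gives the lower bound. It
is at most $\frac12+CR^{-1/2}$ if $d,|w|\le8R^{3/4}$. Finally, for
$|w|>8R^{3/4}$,
\[
e^{w^2/(8R)}k_E(w)\le CR^{-1/2}e^{-d^2/(6R)}e^{-2\sqrt R}e^{-w^2/(32R)}.
\]
By \eqref{eq:diag} and \eqref{eq:schur}, this range contributes at most
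$CR^{-2}\mathcal Q(k_I)$.
\end{proof}

\begin{proposition}\label{prop:gamma}
Let $d=y-x$ and let $\Phi$ be admissible.
\begin{enumerate}[label=(\roman*)]
\item $\IP[\Phi\Gamma_{x,y}]\le C\kappa\,\IP[\Phi]$. If $d\ge8$, then
$\IP[\Phi\Gamma_{x,y}]\le C\kappa\,\IP[\Phi\,\mu(\sigma\le t+2)]$.
\item $\IP[\Gamma_{x,y}]\ge c\kappa\,(\IP\mu(\sigma\le t)-C/d)$.
\item If $\kappa\to0$, $d\ge1/\kappa$, $\IP\mu(\sigma\le t)\to1$ and
$1\le\Phi\le2$, then $\IP[\Phi\Gamma_{x,y}]=\frac\kappa2(\IP[\Phi]+o(1))$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Q=\IP[\Phi\mu(\cdot)]$. For each $s$, erase the slab by Lemma
\ref{lem:erase}, apply Lemma \ref{lem:slab}, and restore the slab by Lemma
\ref{lem:erase} again. Integrating over $s$ gives, for $d\ge8R^{3/4}$,
\begin{gather*}
e^{-C\kappa R-1/(2R)}\,Q(R\le\sigma\le t)\le\IP[\Phi J]
\le e^{C\kappa R}(1+CR^{-1/2})\,Q(\sigma\le t+2R),\\
Q(\sigma<R)+\int_0^RQ(E_s)\,\dd s\le Ce^{C\kappa R}d^{-1}\IP[\Phi].
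\end{gather*}
For smaller $d$, the upper bound on $\IP[\Phi J]$ holds after adding
$2R\,\IP[\Phi]$. Taking $R=1$ and using \eqref{eq:GJ} proves (i) and (ii).

For (iii) take $R=\kappa^{-1/2}$, so that $\IP[\Phi J]=\IP[\Phi]+o(1)$. It
remains to bound the error in \eqref{eq:GJ} for $s\ge R$. The quantity
$\pi_x(s)^2$ is at most the probability that two independent samples of $\mu_x$
are within distance $1$ at time $s$. Once $[s-R,s+R]$ is erased, this
probability is at most $CR^{-1/2}$, since the paths are Brownian bridges on
that interval. Lemma \ref{lem:erase} with four paths gives
$\IP[\pi_x(s)^2\mu(E_s)]\le CR^{-1/2}\IP\mu(E_s)$, and the same holds for
$\pi_y$. By Cauchy--Schwarz, the error has mean $o(\kappa)$.
\end{proof}

\section{Brownian hitting kernels}\label{sec:id}

\subsection{The setting}

In this section Brownian motions have variance $2$ per unit length. The symbol
$\diamond$ denotes max-plus composition; for instance
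$(h\diamond\cM)(y)=\sup_x(h(x)+\cM(x,y))$. Let $\mathbb D\supset\mathbb Q$ be a
countable $\mathbb Q$-subspace of $\R$. We consider random continuous functions
$\cM_{s,t}$ on $\R^2$, for $s<t$ in $\mathbb D$. We write $\cM_t=\cM_{0,t}$ and
$\bar\cM_t(x,y)=\cM_t(x,y)+(x-y)^2/t$, and we assume the following.
\begin{enumerate}[label=(L\arabic*)]
\item $\cM_{s,u}=\cM_{s,t}\diamond\cM_{t,u}$, non-overlapping time intervals
give independent functions, and $\cM_{s,s+t}$ has the law of $\cM_t$. The law
of $\bar\cM_t$ is invariant under all translations of $\R^2$ and under
$(x,y)\mapsto(-x,-y)$.
\item $|\bar\cM_t(x,y)|\le\Xi_t\,t^{1/3}\ln(2+t^{-2/3}(|x|+|y|))$, where
$\IP(\Xi_t>u)\le Ce^{-cu^{3/2}}$ for all $t$ and $u$.
\item The joint law of the restrictions of $\cM_t$ to $(-\infty,-w]^2$ and
$[w,\infty)^2$ is within $Ce^{-cw^3/t^2}$ of the product of its marginals, in
total variation.
\item If $g$ is an independent two-sided Brownian motion, then so is
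$\cM_t\diamond g-(\cM_t\diamond g)(0)$.
\end{enumerate}

\begin{proposition}\label{prop:id}
Under (L1)--(L4), the family $\cM_{s,t}(x,y)$ has the law of $\cL(x,s;y,t)$.
\end{proposition}

\subsection{The hitting kernel and the KPZ fixed point}

For $\alpha>0$, let $\cH(R,\alpha)$ be the set of upper semicontinuous
$h\not\equiv-\infty$ with $h(x)\le R-\alpha x^2$. Let $\cH$ be the union of
these sets. We say that $h$ has compact support if it equals $-\infty$ outside
a bounded set. By (L2), $h\in\cH(R,\alpha)$ implies
$h\diamond\cM_t\in\cH(R',\alpha')$, where $\alpha'>0$ is deterministic and $R'$
has all exponential moments, uniformly in $h$ and in bounded $t$.

Under the infinite measure $\bN$, let $B$ be a two-sided Brownian motion with
$B(0)$ distributed according to Lebesgue measure. It \emph{hits} $h$ at $x$ if
$B(x)\le h(x)$. For complex $a,b$ with positive real parts, put
\[
M_L=e^{aB(-L)+bB(L)-(a^2+b^2)L},\qquad
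K^L(a,b;h)=\bN\big[M_L;\ B\text{ hits }h\text{ in }[-L,L]\big].
\]
Let $q=|a|+|b|$ and $v=\operatorname{Re}(a+b)$. Integrating first over the
height of $B$ gives
\begin{equation}\label{eq:weight}
\bN\Big[|M_L|;\ \min_{[-L,L]}B\le z\Big]\le Cv^{-1}e^{vz+Cq^2L}.
\end{equation}
Since $M_L$ is a martingale in $L$, for $h\in\cH(R,\alpha)$ and
$L\le L'\le L+1$ we get
\begin{equation}\label{eq:Ktail}
|K^{L'}-K^L|\le Cv^{-1}\exp\big(v(R-\alpha L^2)+Cq^2(L+1)\big).
\end{equation}
Thus $K=\lim_LK^L$ exists, is holomorphic in $(a,b)$, and is locally bounded by
$Ce^{C|R|}$ for fixed $\alpha$. Let
$\mathcal C=\{1+ue^{\pm i\pi/4}:u\ge0\}$, oriented upwards. For
$a,b\in\mathcal C$,
\begin{equation}\label{eq:Kbound}
|K(a,b;h)|\le C_{R,\alpha}\exp(C_Rq^2+Cq^3/\alpha),
\end{equation}
where $C$ is absolute. For real $a,b>0$, Girsanov's theorem gives
\begin{equation}\label{eq:Kreal}
(a+b)K(a,b;h)=\DP^{a,b}\big[e^{(a+b)\sup(h+g)}\big].
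\end{equation}
Here $g$ is a Brownian motion with $g(0)=0$, with slope $2a$ on $\R_-$ and
slope $-2b$ on $\R_+$.

Fix $x_1<\dots<x_m$ and $r_1,\dots,r_m$, and let
\[
\Psi_\tau(h)=\IP\big((h\diamond\cL(\cdot,0;\cdot,\tau))(x_i)\le r_i
\text{ for all }i\big),\qquad
K_\tau(a,b;h)=e^{\tau(a^3+b^3)/3}K(a,b;h).
\]
The $\Psi_\tau$ are the transition probabilities of the KPZ fixed point. For
compactly supported $h$, the formula of \cite{MQR} states that
$\Psi_\tau(h)=\det(I-\mathbf K)$ on $L^2(\R_+)^m$, where
\begin{multline}\label{eq:MQR}
\mathbf K_{ij}(u,u')=-\rho\big(2(x_j-x_i),u+r_i-u'-r_j\big)\mathbf 1_{i<j}\\
+\frac1{(2\pi\mathrm i)^2}\iint_{\mathcal C^2}
e^{-x_ia^2+x_jb^2-a(u+r_i)-b(u'+r_j)}K_\tau(a,b;h)\,\dd a\,\dd b.
\end{multline}
This is the kernel displayed in \cite[Section 1.1]{QR}, after substituting
$\mathbf S_{\tau,x}(z)=\frac1{2\pi\mathrm i}\int_{\mathcal C}
e^{\tau a^3/3+xa^2+za}\,\dd a$ for the Airy functions there.

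\begin{lemma}\label{lem:minors}
There is an absolute constant $C_0$ such that the following holds if
$\alpha\tau_0\ge C_0$. Uniformly in $h\in\cH(R,\alpha)$ and
$\tau\in[\tau_0,2\tau_0]$, the function $\Psi_\tau(h)$ is a limit of finite sums
\begin{equation}\label{eq:approx}
\sum_{n\ge0}\int\det\big[K_\tau(a_k,b_l;h)\big]_{k,l\le n}\,\dd\vartheta_n,
\end{equation}
where the $\vartheta_n$ are compactly supported complex measures on
$\mathcal C^{2n}$ that do not depend on $(\tau,h)$.
\end{lemma}

\begin{proof}
On $\mathcal C$ we have $\operatorname{Re}a^3\le C-c|a|^3$. By
\eqref{eq:Kbound}, the integral in \eqref{eq:MQR} converges uniformly if $C_0$
is large. Conjugate the kernel by multiplying it by $e^{-c_iu+c_ju'}$, where
$\frac12>c_1>\dots>c_m>0$. It is then bounded by $C'e^{-c'(u+u')}$, uniformly
in $(\tau,h)$. By Hadamard's inequality the Fredholm series converges
uniformly. Truncating $h$ and passing to the limit, we see that it equals
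$\Psi_\tau(h)$ on all of $\cH(R,\alpha)$. Now truncate the series and the
contours. Each remaining determinant is a combination of minors of the second
term of \eqref{eq:MQR}. By multilinearity, these are integrals of minors of
$K_\tau$.
\end{proof}

\subsection{The mean of the kernel}

The next identity is a relative of Rains' formula \cite{Rains} for last passage
percolation.

\begin{lemma}\label{lem:mean}
For $h\in\cH$, we have $\IP[K(a,b;h\diamond\cM_t)]=K_t(a,b;h)$.
\end{lemma}

\begin{proof}
By analyticity we may take $a,b>0$. By monotone convergence we may take $h$
with compact support. Let $g$ be a driftless Brownian motion with $g(0)=0$, let
$\tilde g=\cM_t\diamond g$ and let $Y=\tilde g-g$. For large $L$, the quantity
$(a+b)K(a,b;h)$ is the mean of
\[
\exp\big((a+b)\sup(h+g)-ag(-L)-bg(L)-(a^2+b^2)L\big).
\]
This functional depends only on the increments of $g$. By (L4) we may replace
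$g$ by $\tilde g$ in it. Girsanov's theorem then gives
\[
(a+b)K(a,b;h)=\IP_L\big[e^{(a+b)\sup(h+\tilde g)}\,e^{-aY(-L)}\,e^{-bY(L)}\big],
\]
where under $\IP_L$ the slope of $g$ is $2a$ on $[-L,0]$, $-2b$ on $[0,L]$ and
$0$ elsewhere.

By (L2), each of the three factors has all its moments bounded in $L$. With
probability tending to one, they are determined by $\cM_t$ and the increments
of $g$ within distance $L/4$ of $0$, $-L$ and $L$ respectively. By (L3) they
are asymptotically independent. Since
$\sup(h+\tilde g)=\sup(h\diamond\cM_t+g)$, we obtain
\begin{equation}\label{eq:eigen}
\IP[K(a,b;h\diamond\cM_t)]=e^{\gamma_t(a)+\gamma_t(b)}K(a,b;h).
\end{equation}
Here $e^{-\gamma_t(b)}$ is the mean of $e^{-bY(0)}$ when $g$ has slope $-2b$ on
$\R_-$ and $0$ on $\R_+$. The same function appears for $a$ by reflection. It
is continuous, and $\gamma_t(0+)=0$.

Let $h$ equal $0$ at $x$ and $-\infty$ elsewhere. Then
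$(a+b)K=e^{(a^2-b^2)x}$, and \eqref{eq:eigen} becomes
\begin{equation}\label{eq:wedge}
\IP\DP^{a,b}\big[e^{(a+b)\sup(\cM_t(x,\cdot)+g)}\big]
=e^{\gamma_t(a)+\gamma_t(b)+(a^2-b^2)x}.
\end{equation}
Replacing $(a,b)$ by $(a+\theta,b-\theta)$ adds $2\theta y$ to $g(y)$. By (L1),
the process $\cM_t(0,y)+2\theta y$ has the law of
$\cM_t(\theta t,y)+\theta^2t$. Hence
\[
\gamma_t(a+\theta)+\gamma_t(b-\theta)
=\gamma_t(a)+\gamma_t(b)+t(a^2-b^2)\theta+t(a+b)\theta^2.
\]
It follows that $\gamma_t(a)-ta^3/3$ is affine, so $\gamma_t(a)=ta^3/3+k_ta$.
Iterating \eqref{eq:eigen} gives $k_{nt}=nk_t$. On the other hand, take $x=0$
and $a=b=t^{-1/3}$ in \eqref{eq:wedge}. By (L2) and Brownian scaling,
$|k_t|\le Ct^{1/3}$ for all $t$. Therefore $k_t=0$.
\end{proof}

\subsection{The covariance of the kernel}

\begin{lemma}\label{lem:cov}
Let $h'=h\diamond\cM_\eps$ and
$\Delta_{ij}=K(a_i,b_j;h')-\IP[K(a_i,b_j;h')]$. As $\eps\to0$, uniformly for
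$h\in\cH(R,\alpha)$ and for $a_i,b_j$ in a compact subset of $\mathcal C$,
\[
\|\Delta_{ij}\|_n=O(\eps^{1/4})\ \text{ for every }n,\qquad
\IP[\Delta_{11}\Delta_{22}-\Delta_{12}\Delta_{21}]=O(\eps^{5/4}).
\]
\end{lemma}

\begin{proof}
Constants may depend on $R$, $\alpha$ and the compact set. A quantity is
\emph{negligible} if it is $O(\eps^n)$ for every $n$. Put
\[
\delta=\tfrac1{100},\quad\eta=\eps^{1/3-\delta},\quad w=\eps^{2/3-\delta},\quad
L=|\ln\eps|^{2/3},\quad\mathcal I=[-L-1,L+1].
\]

\paragraph{Step 1: localization.}
Let $G=\{\Xi_\eps\le\eps^{-\delta/2}\}$. Its complement has negligible
probability. On $G$, for small $\eps$,
\begin{equation}\label{eq:G}
|\bar\cM_\eps|\le\eta/2\text{ on }\mathcal I^2,\qquad
\cM_\eps\le1\text{ on }\R\times\mathcal I,\qquad h'\in\cH(R+1,\alpha/2).
\end{equation}
Call a path $B$ on $\mathcal I$ \emph{low} if $\max B\le|\ln\eps|^{9/10}$, and
\emph{regular} if $|B(y)-B(y')|\le\frac\eta{10}(1+|y-y'|/w)^{1/2}$ for all
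$y,y'$. The \emph{weight} of a set of paths is the $\bN$-integral of
$|M_{L+1}|$ over it. On $\mathcal C$ we have $|M_{L+1}|\le e^{v\max B}$. So low
paths satisfy $|M_{L+1}|\le\eps^{-o(1)}$, and their total weight is at most
$\eps^{-o(1)}$. By Gaussian tail bounds and \eqref{eq:weight}, three sets have
negligible weight: the low irregular paths, the paths with $\min B\le R+1$ that
are not low, and the paths with $\min B\le R+1-\alpha L^2$.

Let $\iota(B)$ be the indicator that $B(y)\le h(x)+\cM_\eps(x,y)$ for some
$|x|\le L$ and $|y-x|\le w$. Suppose that $G$ holds, $B$ is regular and
$|x|\le L$. Since $w^2/\eps\gg\eta$, the function $\cM_\eps(x,\cdot)-B$ attains
its maximum over $\mathcal I$ within distance $w$ of $x$. Together with
\eqref{eq:Ktail}, \eqref{eq:G} and the exponential moments of $R'$, this shows
that
\[
K(a,b;h')=\bN[M_{L+1}\,\iota(B);\ B\text{ low}]
\]
up to an error that is negligible in every $L^n$. We may assume
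$h\not\equiv-\infty$ on $[-L,L]$, since otherwise $\iota=0$.

Let $\mathfrak g(B)=\min_{[-L,L]}(B-h)$. On $G$, a regular path has $\iota=1$
if $\mathfrak g<-\eta$ and $\iota=0$ if $\mathfrak g>\eta$. Since
$\bN(|\mathfrak g|\le\eta)=2\eta$, the first assertion follows.

\paragraph{Step 2: switching.}
Up to a negligible error, the second expectation is the integral of
$\mathcal W\mathfrak c$ over pairs $(B_1,B_2)$ of low paths, with respect to
$\bN^{\otimes2}$. Here $\mathfrak c$ is the covariance of $\iota(B_1)$ and
$\iota(B_2)$ under $\IP$, and
\[
\mathcal W=M_{L+1}^{a_1,b_1}(B_1)M_{L+1}^{a_2,b_2}(B_2)
-M_{L+1}^{a_1,b_2}(B_1)M_{L+1}^{a_2,b_1}(B_2).
\]
Call $y$ a \emph{safe meeting} if $B_1(y)=B_2(y)$ and this common value is at
least $h(x)+2\eta$ for all $|x|\le L$ with $|x-y|<3w$. Safe meetings form a
closed set. Exchanging the two paths after the first one, say $y_0$, is a
measure-preserving involution. It preserves the set of low pairs and changes
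the sign of $\mathcal W$.

On $G$ and for regular paths, no $x$ with $|x-y_0|<3w$ contributes to $\iota$.
So $1-\iota(B_i)=\chi_i^-\chi_i^+$, where $\chi_i^-$ depends only on $B_i$ and
$\cM_\eps$ to the left of $y_0-2w$, and $\chi_i^+$ depends only on them to the
right of $y_0+2w$. By (L3), up to a negligible error,
\[
\mathfrak c=\IP[\chi_1^-\chi_2^-]\,\IP[\chi_1^+\chi_2^+]
-\IP[\chi_1^-]\,\IP[\chi_2^-]\,\IP[\chi_1^+]\,\IP[\chi_2^+].
\]
This expression is invariant under the involution. Hence the pairs with a safe
meeting give a negligible contribution.

\paragraph{Step 3: the remaining pairs.}
Consider a regular pair without a safe meeting, and let
$\mathcal T_i=\{x\in[-L,L]:B_i(x)-h(x)\le\eta\}$. On $G$, only points
$x\in\mathcal T_i$ contribute to $\iota(B_i)$. If $\mathcal T_1$ and
$\mathcal T_2$ are more than $4w$ apart, then $O(L/w)$ applications of (L3)
show that $\mathfrak c$ is negligible. By Step 1, it is also negligible unless
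$|\mathfrak g(B_i)|\le\eta$ for both $i$. Since
$|\mathcal W\mathfrak c|\le\eps^{-o(1)}$, it suffices to bound the measure of
the pairs that are left.

For these pairs put $S=(B_1+B_2)/2$ and $D=B_1-B_2$. Choose
$z_i\in\mathcal T_i$ with $|z_1-z_2|\le4w$. Then $D(z_1)\le2\eta$ and
$D(z_2)\ge-2\eta$. Hence $|D(z_1)|\le3\eta$, $S(z_1)-h(z_1)\le3\eta$ and
$-\eta\le\mathfrak g(S)\le3\eta$. Also, every zero of $D$ is within $3w$ of a
point of $[-L,L]$ where $S-h\le3\eta$.

Divide the line into cells of length $\eta^2$. Mark a cell if it contains a
point of $[-L,L]$ where $S-h\le\mathfrak g(S)+4\eta$. Let $\mathcal N$ be the
set of marked cells and their neighbours; it depends only on the increments of
$S$. Let $I_1$ and $I_2$ be the first and last cells of $\mathcal N$ in which
$D$ visits $[-3\eta,3\eta]$. Then $D$ has no zero before $I_1$ or after $I_2$.

For fixed $I_1,I_2$, the measure of such $D$ is at most $C\eta^3$. Indeed, let
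$z$ be the value of $D$ at the left end of $I_1$. Having no earlier zero has
probability at most $C|z|$, and the visit in $I_1$ has probability at most
$Ce^{-cz^2/\eta^2}$. The integral over $z$ is $C\eta^2$. By the strong Markov
property at the first visit in $I_2$, having no zero after $I_2$ costs a
further factor $C\eta$.

Under $\bN^{\otimes2}$ the pair $(S,D)$ has a product law, and the height of
$S$ is confined to an interval of length $4\eta$. So the remaining pairs have
measure at most $C\eta^4\DP[|\mathcal N|^2]$, where $\DP$ is the law of the
increments of $S$.

\paragraph{Step 4: few cells are marked.}
We show that $\DP(|\mathcal N|>\eps^{-\delta})$ is negligible. This completes
the proof, because $4/3-6\delta>5/4$.

Start $S$ from $0$. Up to negligible probability, $\mathfrak g(S)$ lies in a
fixed interval of length $1/\eps$. By a union bound over levels
$z\in\eta\mathbb Z$, it suffices to work on
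$\{z\le\mathfrak g(S)<z+\eta\}$. Let $m_k$ be the infimum of $S-h$ over the
part of the $k$-th cell that lies in $[-L,L]$. Given the path up to the end of
cell $k-2$, we have $m_k=\eta\xi+m_k'$, where $\xi$ is a standard Gaussian
independent of $m_k'$. For every $u$,
\[
\DP(\xi\le u+5)\le\theta\,\DP(\xi<u)+e^{-L^2/4},\qquad
\theta=e^{6L}=\eps^{-o(1)}.
\]
Therefore
$\mathbf 1_{m_k\ge z}\exp\big(\mathbf 1_{m_k\le z+5\eta}/(2\theta)\big)$ has
conditional mean at most $1+e^{-L^2/4}$. The product of these variables over
the cells of one parity has mean at most $2$. By Markov's inequality, the
probability that $z\le\mathfrak g(S)<z+\eta$ and that at least $n$ of those
cells are marked is at most $2e^{-n/(2\theta)}$. This is negligible for
$n=\eps^{-\delta}/6$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:id}}

Fix $\tau>0$ and a compactly supported $h$. Let $t\in\mathbb D$ satisfy
$0<t\le\tau\min(1,1/(4C_0))$, and put $\alpha=1/(2t)$. We first prove that
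\begin{equation}\label{eq:semigroup}
\IP[\Psi_\tau(h\diamond\cM_t)]=\Psi_{\tau+t}(h).
\end{equation}
Let $\eps=t/N$, $h_0=h$, $h_k=h\diamond\cM_{k\eps}$ and $\tau_k=\tau+t-k\eps$.
Let $j$ be the first $k$ with $h_k\notin\cH(R,\alpha)$, or $N$ if there is no
such $k\le N$.

If $j<N$, choose $x$ with $h_j(x)>R-\alpha x^2$. By (L1) and (L2), with
conditional probability at least $1/2$ we have
$h_N(x)>R-Ct^{1/3}-\alpha x^2$. The function $h_N$ does not depend on $N$, and
$\sup_x(h_N(x)+\alpha x^2)<\infty$ by (L2). Hence
\begin{equation}\label{eq:stop}
\sup_N\IP(j<N)\to0\qquad\text{as }R\to\infty.
\end{equation}

Fix a large $R$. By Lemma \ref{lem:mean}, the matrices
$\mathbf A_k=[K_{\tau_k}(a_i,b_l;h_k)]_{i,l\le n}$ form a martingale, which is
bounded for $k<j$. Expand $\det\mathbf A_{k+1}$ in powers of
$\mathbf A_{k+1}-\mathbf A_k$, and sum the expectations over $k<j$. The linear
terms vanish. The quadratic terms are $2\times2$ minors of the increment,
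multiplied by bounded cofactors. By Lemma \ref{lem:cov} they sum to
$O(N\eps^{5/4})$.

By the same lemma, the increments are at most $\eps^{1/5}$, apart from an event
that contributes negligibly to all their moments. By orthogonality, the sum of
their mean squares is at most $\IP[|\mathbf A_j|^2]=O(1)$. So the higher order
terms sum to $O(\eps^{1/5})$. Thus
$\IP[\det\mathbf A_j]\to\det\mathbf A_0$ as $N\to\infty$, locally uniformly on
$\mathcal C^{2n}$.

By \eqref{eq:G}, $h_j\in\cH(R+1,\alpha/2)$ with probability tending to one, and
the moments of $\mathbf A_j$ are bounded. Applying Lemma \ref{lem:minors} on
this set gives $\IP[\Psi_{\tau_j}(h_j)]\to\Psi_{\tau+t}(h)$. Since
$0\le\Psi\le1$, this and \eqref{eq:stop} prove \eqref{eq:semigroup}.

By monotone convergence, \eqref{eq:semigroup} extends to all $h\in\cH$. By
iteration it extends to all positive $t\in\mathbb D$. Now let $\tau\to0$. As
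$h\diamond\cM_t$ is continuous, we find that it has the law of the KPZ fixed
point at time $t$ started from $h$. By (L1), the process
$t\mapsto\cM_{s,s+t}(x,\cdot)$ is therefore the KPZ fixed point started from a
narrow wedge at $x$.

We conclude with the theorem of Dauvergne and Zhang \cite[Theorem 1.1 and
Remark 1.2]{DZ}. It states that a random function, indexed by a countable dense
set, is a restriction of the directed landscape if it satisfies the reverse
triangle inequality, has independent time increments, and has the multi-time
laws of the narrow wedge KPZ fixed point from each starting point. \qed

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Theorem \ref{th:exp}: the upper bounds}

\paragraph{Increments.}
Let $X=F(y)-F(x)$ and $|a|\le2$. Adding a point changes $X$ by at most
$|\beta|$, so $e^{aX}$ is admissible. Propositions \ref{prop:ibp} and
\ref{prop:gamma}(i) give $|\IP[Xe^{aX}]|\le C|a|\kappa|y-x|\,\IP[e^{aX}]$.
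Hence, for every horizon $t>0$,
\begin{equation}\label{eq:incr}
\IP\big[e^{a(F(y)-F(x))}\big]\le e^{Ca^2\kappa|y-x|},\qquad|a|\le2.
\end{equation}
Thus $\|X\|_q\le C(\sqrt{q\kappa|y-x|}+q)$. Dyadic chaining then yields, for
$q\ge4$ and $N\ge1$,
\begin{equation}\label{eq:chain}
\Big\|\max_{|j|\le N}|F(j/\kappa)-F(0)|\Big\|_q\le C\big(\sqrt{qN}+qN^{1/4}\big).
\end{equation}

\paragraph{Fluctuations.}
Assume $H\ge1$ and let $\bar F=F(0)-\IP[F(0)]$. In Proposition \ref{prop:ibp}
take $X=F(0)$ and $y_1=0$, and let $y_2\to\infty$. Translations are mixing, so
for non-decreasing $\phi$,
\begin{equation}\label{eq:var}
\IP[\bar F\phi(\bar F)]
=\int_0^\infty\IP\Big[\int\phi'(\bar F+\zeta)\,\dd\mathfrak m_{0,y}\Big]\dd y.
\end{equation}
By the Cameron--Martin formula and shear invariance,
$Z_t(x)\mu_x[e^{\theta(B_{s'}-B_s)}]$ has the law of
$e^{\theta^2(s'-s)/2}Z_t$. Choosing $\theta=\pm w/(s'-s)$, we get
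\begin{equation}\label{eq:shear}
\mu_x\big(\pm(B_{s'}-B_s)\ge w\big)
\le\exp\Big(F^*-F(x)-\frac{w^2}{2(s'-s)}\Big),
\end{equation}
where $F^*$ has the law of $F(0)$. For the polymers started at $0$ and $y$,
switching gives
\begin{equation}\label{eq:meet}
\mu(\sigma\le t+2)=2\mu(D_{t+2}<0)
\le2\mu_0(B_{t+2}\ge y/2)+2\mu_y(B_{t+2}\le y/2).
\end{equation}
We have $\min(1,e^{u-v})\le(1+|u|)/v$ for $v>0$. So the $L^q$ norm of
\eqref{eq:meet} is at most $C\min(1,t(1+\|\bar F\|_q)/y^2)$.

For $q\ge2$, let $Y=(\bar F^2+q^2)^{1/2}$ and $\phi(u)=u(u^2+q^2)^{q/2-1}$.
Then $Y^{q-2}$ is admissible and $\phi'(\bar F+\zeta)\le CqY^{q-2}$. By
\eqref{eq:var}, Proposition \ref{prop:gamma}(i) and H\"older's inequality,
\[
\|Y\|_q^2\le q^2+Cq\kappa\Big(1+\sqrt{t\|Y\|_q}\Big).
\]
Since $\kappa\sqrt t=\sqrt2H^{3/2}$, it follows that
\begin{equation}\label{eq:onept}
\|\bar F\|_q\le C(q+q^{2/3}H).
\end{equation}

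\paragraph{The path.}
By \eqref{eq:shear},
\[
\IP\mu_0\big(|B_{s'}-B_s|^2\ge v(s'-s)\big)\le2e^{-v/4}+4\IP(|\bar F|\ge v/8).
\]
Kolmogorov's chaining argument and \eqref{eq:onept} give
\begin{equation}\label{eq:path}
\IP\mu_0\Big[\sup_{s\le t}|B_s|^{2q}\Big]^{1/q}\le Ct(q+q^{2/3}H).
\end{equation}

\paragraph{The mean.}
We have $\ln Z_{2t}-\ln Z_t=\ln\mu_0[e^{\tilde F(B_t)}]$, where $\tilde F$ is
an independent copy of $F$. By Jensen's inequality,
$\IP[\ln Z_{2t}]\ge2\IP[\ln Z_t]$. For the converse, let $\theta=H/\ell$. By
\eqref{eq:chain} on dyadic blocks, the supremum of
$\tilde F(z)-\tilde F(0)-\theta|z|$ over $z\in\kappa^{-1}\mathbb Z$ has mean at
most $CH$. We handle the increment of $\tilde F$ from this grid to $B_t$ by
Jensen's inequality in $\tilde F$ and \eqref{eq:incr}. This gives
\[
\IP[\ln Z_{2t}]-2\IP[\ln Z_t]\le CH+\IP\big[\ln\mu_0[e^{\theta|B_t|}]\big]
\le CH+\theta^2t/2+C\|\bar F\|_2\le CH,
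\]
where the second inequality uses shear invariance. Summing over the times
$2^jt$ with weights $2^{-j-1}$, we obtain
\begin{equation}\label{eq:mean}
0\le pt-\IP[\ln Z_t]\le CH.
\end{equation}
The bounds \eqref{eq:onept}--\eqref{eq:mean} prove Theorem \ref{th:exp}, except
for the lower bounds on the variance and on $|B_t|$.

\subsection{Tightness}

Write $\cY(x,y)=\cY(x,0;y,1)$, and put
\[
\sF^\theta(x)=H^{-1}\ln\int e^{H(\cY(x,y)+2\theta y)}\dd y,\qquad
\sF(x)=\sF^0(x)=\frac{F(\ell x)-pt}H.
\]

\begin{proposition}\label{prop:tight}
If $T\to\infty$, then along a subsequence $\cY(x,s;y,u)$, for $s<u$ in
$\mathbb D$, converges in finite-dimensional distributions to a family
$\cM_{s,u}(x,y)$ that satisfies (L1)--(L3). Jointly, $\sF^\theta(x)$ converges
to $\max_y(\cM_1(x,y)+2\theta y)$.
\end{proposition}

\begin{proof}
We measure space in units of $\ell$ and time in units of $t$. It is enough to
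prove the estimates on $[0,1]$, because other durations amount to changing $t$.
Let $[x]$ be $x$ rounded towards $0$ to the grid $(\kappa\ell)^{-1}\mathbb Z$,
whose mesh is $1/(2H^2)$. For an interval $I$ and $w\ge1$, put
\[
\|\mathsf a\|_I=\frac1{2H}\ln\Big(\frac1{|I|}\int_Ie^{2H|\mathsf a|}\Big),\qquad
\delta(w)=C\exp\big(-c\min(w^3,w\sqrt H)\big).
\]
By \eqref{eq:incr} and Kolmogorov's criterion, $\sF([\cdot])$ is asymptotically
equicontinuous on compact sets. Also $\sF(x)-\sF([x])\to0$ in probability, and
\begin{equation}\label{eq:cell}
\IP\big[\exp\big(2H\|\sF-\sF([\cdot])\|_I\big)\big]\le C.
\end{equation}
By \eqref{eq:chain}, \eqref{eq:onept} and \eqref{eq:mean}, we have
$|\sF([\cdot])|\le w^2$ on $[-w,w]$ with probability at least $1-\delta(w)$.

\paragraph{Comparison with sloped boundary conditions.}
We use a comparison in the spirit of \cite{CP}. By shear invariance,
$\sF^\theta(x)-2\theta x-\theta^2$ has the law of $\sF$ as a process in $x$.
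Let $\mu_x^\theta$ be the polymer measure associated with $\sF^\theta(x)$. By
\eqref{eq:path} and Markov's inequality, with probability at least
$1-\delta(w)$,
\begin{equation}\label{eq:tube}
\mu_x^\theta\Big(\sup_{s\le1}|B_s-x-\theta s|<w\Big)\ge3/4.
\end{equation}
Suppose this holds for $(x,\theta)=(-w,3w)$ and $(w,-3w)$. By monotonicity,
$\mu_x^{3w}(B_1\ge w)$ and $\mu_x^{-3w}(B_1\le-w)$ are at least $3/4$ for all
$|x|\le w$. For $x<x'$, the function $\Lambda=\cY(x',\cdot)-\cY(x,\cdot)$ is
non-decreasing, and
\[
e^{H(\sF^\theta(x')-\sF^\theta(x))}=\mu_x^\theta\big[e^{H\Lambda(B_1)}\big]
=\mu_{x'}^\theta\big[e^{-H\Lambda(B_1)}\big]^{-1}.
\]
So for all $x<x'$ and $y$ in $[-w,w]$,
\begin{equation}\label{eq:sandwich}
\sF^{-3w}(x')-\sF^{-3w}(x)-\frac1H\le\cY(x',y)-\cY(x,y)
\le\sF^{3w}(x')-\sF^{3w}(x)+\frac1H.
\end{equation}
Time reversal gives the same comparison in the second variable. Hence
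$\cY([\cdot],[\cdot])$ is asymptotically equicontinuous. Moreover, in
probability, $\cY(x,y)-\cY([x],[y])\to0$ and
$\|\cY(x,\cdot)-\cY([x],[\cdot])\|_I\to0$, and likewise in the other variable.

If \eqref{eq:tube} holds for $x=\theta=0$, then Jensen's inequality gives
\[
|\cY(0,0)-\sF(0)|\le\|\cY(0,\cdot)-\cY(0,0)\|_{[-w,w]}+H^{-1}\ln(4w).
\]
Together with \eqref{eq:cell} and \eqref{eq:sandwich}, this shows that for all
$H\ge1$,
\begin{equation}\label{eq:box}
\IP\Big(\max_{|x|,|y|\le1}|\cY([x],[y])|+\|\cY(0,\cdot)\|_{[0,1]}>Cw^2\Big)
\le C\delta(w).
\end{equation}
We can therefore extract a subsequence along which the grid functions converge
in law, locally uniformly, to continuous functions $\cM_{s,u}$. The symmetries
and the independence in (L1) pass to the limit. Property (L2) follows from
\eqref{eq:box} by stationarity and a union bound over boxes.

\paragraph{Composition.}
Let $\mathsf a=\cY(x,s;\cdot,u)$, and let $\mathsf b$ be either
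$\cY(\cdot,u;y,v)$ or a linear function. We claim that
\begin{equation}\label{eq:laplace}
H^{-1}\ln\int_\R e^{H(\mathsf a+\mathsf b)}
\end{equation}
converges, jointly with the above, to the maximum of the sum of their limits.
On a compact interval, the upper bound follows from Cauchy--Schwarz and the
estimates on $\|\cdot\|_I$. The lower bound follows from Jensen's inequality on
a small interval around the maximizer.

For the tails, remove the parabolic and linear parts of $\mathsf a$ and
$\mathsf b$. By \eqref{eq:box}, stationarity and a union bound, what remains
has $\|\cdot\|_{[j,j+1]}\le|j|$ for all $|j|\ge j_0$, with probability close to
one if $j_0$ is large. The interval $[j,j+1]$ then contributes at most
$e^{H(C|j|-cj^2)}$ to the integral, with constants depending on the fixed
arguments. This proves the claim. It gives the composition rule in (L1) and the
limit of $\sF^\theta$.

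\paragraph{Locality.}
Suppose that \eqref{eq:tube} holds for $(x,\theta)=(0,w)$. By monotonicity in
the endpoints, every point-to-point polymer with $x,y\le0$ reaches $2w$ with
probability at most $1/3$. So, on $(-\infty,0]^2$, the function $\cY$ is within
$1/H$ of its version restricted to paths that stay below $2w$. That version
depends only on the environment to the left of $2w+1/\ell$, and
$\ell\to\infty$. Translating and reflecting this statement gives (L3).
\end{proof}

\subsection{An invariant profile}

\begin{proposition}\label{prop:inv}
In the setting of Proposition \ref{prop:tight}, let $s>0$ be in $\mathbb D$.
There is a continuous process $\sU'$, independent of $\cM_s$, such that
$\sU=\cM_s\diamond\sU'-(\cM_s\diamond\sU')(0)$ is continuous and satisfies
\[
\IP[\sU(y)^2]\ge cy,\qquad\IP[\sU(y)^4]\le Cy^2\qquad(y>0).
\]
If $\kappa\to0$, then $\sU$ and $\sU'$ are two-sided Brownian motions of
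variance $2$, so (L4) holds.
\end{proposition}

\begin{proof}
We first show that long polymers meet. Fix the parameters, and consider the
polymers of length $t'$ started at $0$ and at $y>0$. The function
$\Lambda(z)=\ln Z(y,0;z,t')-\ln Z(0,0;z,t')$ is non-decreasing, and
$\IP[\Lambda(w)-\Lambda(-w)]=2wy/t'$ by shear invariance. Switching gives
\[
\mu(\sigma>t')=\iint_{z<z'}\big(1-e^{\Lambda(z)-\Lambda(z')}\big)\,
\mu_0(B_{t'}\in\dd z)\,\mu_y(B_{t'}\in\dd z').
\]
Hence $\IP\mu(\sigma>t')\le2wy/t'+2\IP\mu_0(|B_{t'}|>w-y)$. Take
$w=(t')^{3/4}$. By \eqref{eq:path}, the bound tends to $0$ as $t'\to\infty$,
locally uniformly in $y$.

Along our sequence, we can thus choose $t'\gg t$ with the following property.
For each fixed $y$, polymers of any length at least $t'/2$, started at distance
$\ell y$, meet with probability tending to one. Let $\sU_*$ be the process
$H^{-1}\ln(Z_{t'}(\ell\,\cdot)/Z_{t'}(0))$, and define $\sU_*'$ in the same way
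from the environment on $(ts,t']$. Then $\sU_*'$ is independent of
$\cY(\cdot,0;\cdot,s)$. Up to an additive constant, $\sU_*(x)$ equals
\eqref{eq:laplace} with $\mathsf a=\cY(x,0;\cdot,s)$ and $\mathsf b=\sU_*'$.

The bounds \eqref{eq:incr} and \eqref{eq:chain} do not depend on the horizon.
They give tightness on the grid, the estimate \eqref{eq:cell}, and
$\IP(\|\sU_*'\|_{[j,j+1]}>|j|)\le Cj^{-2}$. So the argument for
\eqref{eq:laplace} applies. Along a further subsequence we obtain limits
$\sU,\sU'$ related as stated. The fourth moment bound follows from
\eqref{eq:incr}. The second moment bound follows from Proposition
\ref{prop:ibp} with $\phi(u)=u$, Proposition \ref{prop:gamma}(ii) and uniform
integrability.

Now suppose that $\kappa\to0$. Let $X_*=\sum_ic_i\sU_*(x_i)$ with
$\sum_ic_i=0$, and let $X$ be its limit. Let $\phi$ be bounded with two bounded
derivatives. In Proposition \ref{prop:ibp}, the shift in the argument of
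$\phi'$ is now $O(1/H)$. Also, $\phi'(X_*)$ is a linear combination of
admissible functionals with values in $[1,2]$. By Proposition
\ref{prop:gamma}(i) and (iii), and since $\kappa\ell=2H^2$,
\[
\IP\big[\phi(X)(\sU(y_2)-\sU(y_1))\big]
=\IP[\phi'(X)]\int_{y_1}^{y_2}\sum_ic_i\sgn(x_i-y)\,\dd y.
\]
By linearity, $\IP[X\phi(X)]=v\,\IP[\phi'(X)]$ with
$v=2\int(\sum_ic_i\mathbf 1_{x_i>y})^2\dd y$. By Stein's characterization, $X$
is a centered Gaussian variable of variance $v$. So $\sU$ is a Brownian motion
of variance $2$, and the same argument applies to $\sU'$.
\end{proof}

\subsection{Proof of Theorem \ref{th:exp}: the lower bounds}

Suppose that $\Var(\ln Z_t)/H^2\to0$ along a sequence with $T\to\infty$, and
take a limit $\cM$ as in Proposition \ref{prop:tight}. Then $\sF(0)$ converges
to a constant $c_0$. By shear invariance, almost surely,
\[
\max_y(\cM_1(x,y)+2\theta y)=c_0+2\theta x+\theta^2
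\qquad\text{for all rational }x,\theta.
\]
Optimizing over $\theta$ gives $\cM_1(x,y)\le c_0-(x-y)^2$. The maximum can
then be attained only at $y=x+\theta$, so equality holds there, and everywhere
by continuity.

In Proposition \ref{prop:inv} with $s=1$, the function $\sU(x)+x^2$ is
therefore convex. It is locally Lipschitz, so $\sU(y)/\sqrt y\to0$ almost
surely as $y\downarrow0$. This contradicts the two moment bounds of that
proposition, and the lower bound on the variance is proved.

Finally, \eqref{eq:var}, Proposition \ref{prop:gamma}(i) and \eqref{eq:meet}
give $\Var(\ln Z_t)\le C\kappa(1+\IP\mu_0[|B_t|])$. This yields the lower bound
on $\IP\mu_0[|B_t|]$. \qed

\subsection{Proof of Theorems \ref{th:goe} and \ref{th:dl}: identification of
the limit}

Choose $\mathbb D$ to contain the finitely many times under consideration. By
Propositions \ref{prop:tight} and \ref{prop:inv}, every subsequence has a
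further subsequence along which $\cY$ converges to a family satisfying
(L1)--(L4). By Proposition \ref{prop:id}, this family is $\cL$. This proves
Theorem \ref{th:dl}.

Proposition \ref{prop:tight} also gives
$(\ln Z_t-pt)/H\cvlaw\max_y\cL(0,0;y,1)$. This variable has the one-point law
of the flat KPZ fixed point, whose distribution function is
$F_{\mathrm{GOE}}(4^{1/3}\,\cdot)$; see \cite[Section 2.1]{QR}. Since
$4^{-1/3}H=\frac12T^{1/3}$, Theorem \ref{th:goe} follows. \qed

\subsection{Proof of Corollary \ref{cor}: uniformity in time}

Let $\theta=(p-\lambda\nu)/\kappa^2$. Fix a large $T$ and take $t=T/\kappa^2$.
By the point-to-point version of \eqref{eq:cosco},
\[
H\,\cY(0,0)+\theta T-\ln\sqrt{2H}\cvlaw\ln\mathcal Z_{T^{1/4}}(1,0).
\]
By \cite{ACQ}, the family $(\ln\mathcal Z_{T^{1/4}}(1,0)+T/24)/T^{1/3}$ is
tight as $T\to\infty$. By \eqref{eq:box}, $\cY(0,0)$ is tight uniformly in all
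parameters. Hence $\limsup|\theta+1/24|\le CT^{-2/3}$. As $T$ is arbitrary,
$\theta\to-1/24$.

For the second assertion, it suffices to consider sequences of times along
which $T$ converges in $[1,\infty]$. Note that $\ln Z_t-pt=\ln W_t-\theta T$.
If the limit of $T$ is finite, we use \eqref{eq:cosco} and the $L^2$ continuity
of $\mathcal Z_{\beta^*}$ in $\beta^*$.

If the limit is infinite, the first expectation converges to its GOE value by
Theorem \ref{th:goe}. So does the second. Indeed, by the finite case, for each
$T$ it is approximated arbitrarily well by a polymer with the same $T$ and a
small enough $\kappa$, and Theorem \ref{th:goe} applies to these polymers too.
\qed

\end{document}
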